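# Real Ginibre statistics in the bulk of the spectrum of random quantum operations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the evolution operator of a quantum operation on a $d$-level system, generated by a Haar random interaction with a $k$-level environment. Bruzda, Cappellini, Sommers and Życzkowski conjectured that its spectral statistics are those of the real Ginibre ensemble. We prove this for the local eigenvalue process at every point of the bulk, on and off the real axis, whenever $k\ge d^\delta$ for some fixed $\delta>0$. The result covers the flat measure on the set of all quantum operations, and random complementary maps with equal input and output dimensions.

## 1. Introduction

The ensembles of Ginibre [1] entered the theory of open quantum systems when Grobe, Haake and Sommers [2] found their level repulsion in dissipative chaotic maps. Agreement with the local Ginibre statistics is now a standard test of dissipative quantum chaos [3]. The basic model of generic open dynamics is the random quantum operation

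$$\Phi(\rho)=\operatorname{tr}_{\mathbb C^k}(V\rho V^*)=\sum_{i=1}^kK_i\rho K_i^*,\tag{1.1}$$

where $V:\mathbb C^d\to\mathbb C^d\otimes\mathbb C^k$ is a Haar distributed isometry. For $k=d^2$ this gives the flat measure on the convex set of all operations. Bruzda, Cappellini, Sommers and Życzkowski [4] conjectured that the rescaled $d^2\times d^2$ matrix $\Phi$ has the spectral statistics of the real Ginibre ensemble. Fischmann, Bruzda, Khoruzhenko, Sommers and Życzkowski [5] extended this picture to complementary maps by means of the induced Ginibre ensemble. Both papers give heuristic and numerical evidence.

Rigorous work on such operators has dealt with global questions, such as the spectral gap [6, 7] and the limiting spectral distribution of self-adjoint channels [8]. Local bulk universality for matrices with independent entries was proved under a four-moment condition by Tao and Vu [9]. The condition was removed by Maltsev and Osman [10], Dubova and Yang [11] and Osman [12], and sparse complex matrices were treated in [13]. These theorems do not apply to (1.1). Its $d^4$ entries are functions of $O(kd^2)$ parameters, so for $k\ll d^2$ their joint law is singular.

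We recall the limits in question [14, 15]. Let $\lambda_j$ be the eigenvalues of a real Ginibre matrix of even size $N$ with entries of variance $1/N$, and let $|z_0|<1$. The points $\sqrt N(\lambda_j-z_0)$ converge in distribution to a point process on $\mathbb C$. For non-real $z_0$ it is the determinantal process $\mathsf{Gin}_{\mathbb C}$ with kernel $\pi^{-1}\exp(z\bar w-|z|^2/2-|w|^2/2)$. For real $z_0$ it is a Pfaffian process $\mathsf{Gin}_{\mathbb R}$, which consists of conjugate pairs and of real points of density $1/\sqrt{2\pi}$.

**Theorem 1.1.** *Fix $\delta>0$ and $|z_0|<1$. Let $d\to\infty$ with $k\ge d^\delta$, and let $\lambda_j$ be the eigenvalues of the operation (1.1). Then the point process formed by the points*

$$d\,(\sqrt k\,\lambda_j-z_0),\qquad j=1,\dots,d^2,$$

*converges in distribution, in the vague topology, to $\mathsf{Gin}_{\mathbb R}$ if $z_0$ is real, and to $\mathsf{Gin}_{\mathbb C}$ otherwise.*

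There is no upper restriction on $k$ and no averaging over $z_0$. The limits are simple point processes and the spectrum is symmetric under conjugation. Hence for real $z_0$ the real eigenvalues by themselves converge to the real points of $\mathsf{Gin}_{\mathbb R}$. For $k=d$ the complementary map of [5] has the law (1.1), so it is covered too.

The proof follows the three-step strategy of Erdős, Schlein and Yau (see [16]). Independence is replaced by an exact integration by parts formula, as in Stein's method for Laplace eigenfunctions [17, 18]. The local laws use the method of characteristics [19, 20], and the role of resolvent chains in bulk universality was identified in [10, 13]. For the Gaussian-divisible step we project a few rows onto the kernel of the others. A projection of this kind was used in [21], and determinants of Gaussian analytic functions were studied in [22]. The two main new ingredients are:

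- control of the tensor structure of $\Phi$, down to the optimal scale, through partial traces of the resolvent;
- a reduction of the characteristic polynomial to a small Gaussian pencil, which works for real matrices with a Gaussian component of variance just above $d^{-2}$.

Section 2 sets up the integration by parts, and Section 3 proves the local laws. Section 4 treats operations with a small Gaussian component, and Section 5 removes that component. Several computations are placed in the appendices.

## 2. Random quantum operations and integration by parts

We may assume $\delta\le1$. Put

$$N=d^2-1,\quad \gamma=\delta/10,\quad \varepsilon=N^{-\gamma},\quad T=N^{\gamma/10^4},\quad t=T/N .$$

We write $\|\cdot\|_p$ for Schatten norms and $\|\cdot\|$ for the operator norm. An event holds *with overwhelming probability* (w.o.p.) if its complement has probability smaller than every power of $N$. The notation $A\prec B$ means that $|A|\le N^\alpha B$ w.o.p. for each $\alpha>0$, uniformly in the parameters. For polynomially bounded variables and deterministic $B\ge N^{-C}$ this is equivalent to the corresponding bounds on all moments. It therefore passes through conditional expectations and integrals over parameters.

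### 2.1. The Bloch matrix

Let $\mathcal H$ be the space of traceless $d\times d$ matrices. It is invariant under $\Phi$, and $\Phi$ acts as the identity on the quotient. In a Hermitian orthonormal basis of $\mathcal H$,

$$X=d\sqrt{k/N}\;\Phi|_{\mathcal H}$$

is a real $N\times N$ matrix. It suffices to prove Theorem 1.1 for the points $\sqrt N(\lambda_j(X)-z_0)$.

Let $\Phi_0(b)=\Phi(b)-\operatorname{tr}(b)I/d$, and let $\dagger$ denote the adjoint of a map. The following bounds are essentially known [7], and a short proof is given in Appendix A.

**Lemma 2.1.** $\|\Phi_0\|_{2\to2}\prec k^{-1/2}$ *and* $\|\Phi_0(I)\|\prec k^{-1/2}$.

Thus $\|X\|\prec1$, and w.o.p. both norms are at most $\varepsilon$. Then $\Phi$ and $\Phi^\dagger$ have $\infty\to\infty$ norm at most 2, and interpolation gives

$$\|\Phi_0\|_{p\to p}+\|\Phi_0^\dagger\|_{p\to p}\le C\varepsilon^{2/p},\qquad p\ge2.\tag{2.1}$$

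### 2.2. Integration by parts

For $a,b\in\mathcal H$ we have $\operatorname{tr}(a\Phi(b))=\operatorname{tr}(AB)$, with $A=a\otimes I$ and $B=VbV^*$. Let $\Omega$ be a GUE matrix of size $kd$ with $\mathbb E\operatorname{tr}(\Omega S)\operatorname{tr}(\Omega S')=\operatorname{tr}SS'$. Let $\partial_\Omega$ be the derivative at $u=0$ along $V\mapsto e^{iu\Omega}V$.

Since $B$ is traceless, $\mathbb E_\Omega[\Omega,[\Omega,B]]=2kd\,B$. So $\mathbb E_\Omega\partial_\Omega^2X=-2kd\,X$. Put $Z=(2kd)^{-1/2}\partial_\Omega X$. Given $V$, this is a centred real Gaussian matrix. Invariance of the Haar measure yields

$$\mathbb E\,\ell(X)f(X)=\mathbb E\,\ell(Z)\,\mathrm Df(X)[Z]\tag{2.2}$$

for every linear form $\ell$ and smooth $f$.

Write $\mathbb E_Z$ for the conditional Gaussian average, and put $z(a,b)=\operatorname{tr}(aZb)$. We have $\partial_\Omega\operatorname{tr}AB=i\operatorname{tr}\Omega[B,A]$. Expanding the product of two commutators gives

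$$\begin{aligned}\mathbb E_Z\,z(a,b)z(a',b')={}&\frac1N\operatorname{tr}(aa')\operatorname{tr}(bb')+\frac d{2N}\Big(\operatorname{tr}aa'\Phi_0(b'b)+\operatorname{tr}a'a\,\Phi_0(bb')\Big)\\&-\frac d{2N}\Big(\operatorname{tr}\Phi^\dagger(a)b\,\Phi^\dagger(a')b'+\operatorname{tr}\Phi^\dagger(a)b'\Phi^\dagger(a')b\Big).\end{aligned}\tag{2.3}$$

The first term is the real Ginibre covariance. The whole expression is polynomially bounded in $d$, uniformly in $k$.

Let $\mathbb F=\mathbb R$ if $z_0$ is real, and $\mathbb F=\mathbb C$ otherwise. Let $\Xi,\Xi'$ be independent Ginibre matrices over $\mathbb F$ with entries of variance $1/N$. For $0\le s\le t$ put

$$X_s=\sqrt{1-s}\,X+\sqrt s\,\Xi,\qquad Z_s=\sqrt{1-s}\,Z+\sqrt s\,\Xi' .$$

Then (2.2) also holds for $(X_s,Z_s)$, with $\ell$ real-linear and $\mathbb E_Z$ including the average over $\Xi'$.

### 2.3. Partial traces and covariance estimates

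Identify a finite family $\mathcal A=(a_l)$ of $d\times d$ matrices with the linear map that has these columns. Define

$$\|\mathcal A\|_\flat^2=d^{-1}\max\Big(\big\|\textstyle\sum a_la_l^*\big\|,\ \big\|\sum a_l^*a_l\big\|\Big).$$

The two partial traces of an operator on $\mathcal H$ are given by

$$\mathcal T_L(\mathcal A\mathcal B^*)=d^{-1}\textstyle\sum a_lb_l^*,\qquad \mathcal T_R(\mathcal A\mathcal B^*)=d^{-1}\sum b_l^*a_l .$$

The symbol $\mathcal T$ stands for either of them. They are positive maps, $\mathcal T(I)=Nd^{-2}I$, and $\|\mathcal T(\mathcal A\mathcal B^*)\|\le\|\mathcal A\|_\flat\|\mathcal B\|_\flat$. Let $\mathsf L_B$ and $\mathsf R_B$ be left and right multiplication by $B$, compressed to $\mathcal H$. Then $\operatorname{Tr}(S\mathsf L_B)=d\operatorname{tr}(B\,\mathcal T_LS)$, and likewise for $\mathsf R_B$ and $\mathcal T_R$.

Bold letters denote Hermitisations, $\mathbf Z=\begin{pmatrix}0&Z\\Z^*&0\end{pmatrix}$. For a $2N\times2N$ matrix $A$ we use the following notation.

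- $[A]$ is the $2\times2$ matrix with entries $N^{-1}\operatorname{Tr}A_{ij}$. We identify $2\times2$ matrices with block-scalar ones.
- $\mathcal S[A]=\operatorname{diag}([A]_{22},[A]_{11})$.
- $\|A\|_*$ is the maximum, over the blocks of $A$ and $A^*$, of the infimum of $\|\mathcal A\|_2\|\mathcal B\|_\flat$ over factorisations $\mathcal A\mathcal B^*$ of that block.

**Lemma 2.2.** *With overwhelming probability the following holds for all $A,B$. Each of $\mathbb E_Z\operatorname{Tr}(A\mathbf Z)\operatorname{Tr}(B\mathbf Z)$ and $\mathbb E_Z\operatorname{Tr}(A\mathbf ZB\mathbf Z)$ differs by at most $C\varepsilon\|A\|_*\|B\|_*$ from its value for a real Ginibre matrix $Z$.*

Put $\mathcal E(A,B)=N^{-1}\|A\|_2\|B\|_2+\varepsilon\|A\|_*\|B\|_*$. Evaluating the Ginibre averages, we obtain

$$\mathbb E_Z|\operatorname{Tr}A\mathbf Z_s|^2\le C\mathcal E(A,A),\qquad \big|\mathbb E_Z\operatorname{Tr}A\mathbf Z_sB\mathbf Z_s-\operatorname{Tr}A\,\mathcal S[B]\big|\le C\mathcal E(A,B).\tag{2.4}$$

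For $0\le r\le1$, $z\in\mathbb C$ and $\eta>0$ define

$$Y=\sqrt rX_s-z,\qquad P=(YY^*+\eta^2)^{-1},\qquad Q=(Y^*Y+\eta^2)^{-1},$$

$$G=(\mathbf Y-i\eta)^{-1}=\begin{pmatrix}i\eta P&PY\\Y^*P&i\eta Q\end{pmatrix},\qquad |G|=\operatorname{diag}(P^{1/2},Q^{1/2}),$$

$$\varrho=\frac\eta N\operatorname{Tr}P,\qquad\Gamma=1+\max_{\mathcal T,j}\|\mathcal T(|G|_{jj})\|,\qquad\Lambda=\varepsilon+\frac1{N\eta}.$$

Since $\operatorname{Tr}|G|\le CN\Gamma$, factorising through $|G|^{1/2}$ gives

$$\|G\|_2^2\le CN\Gamma/\eta,\qquad\|G\|_*\le C\sqrt N\,\Gamma,\qquad\mathcal E(G,G)\le CN\Lambda\Gamma^2 .\tag{2.5}$$

If $A=|G|^{1/2}\tilde A|G|^{1/2}$ and $B=|G|^{1/2}\tilde B|G|^{1/2}$, then $\|A\|_*\le(\Gamma/\eta)^{1/2}\|\tilde A\|_2$ and

$$\mathcal E(A,B)\le\Lambda\Gamma\eta^{-1}\|\tilde A\|_2\|\tilde B\|_2 .\tag{2.6}$$

Let $\tau$ denote any of the four matrices $\mathcal T(\eta P)$, $\mathcal T(\eta Q)$.

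**Lemma 2.3.** *Let $|z|\le C$ and $r+\eta\ge c>0$. Then*

$$\mathbb E_Z\mathbf Z_sG\mathbf Z_s=i\varrho+\Sigma_1+\Sigma_2,\qquad\|\Sigma_1\|\prec\Lambda\Gamma .$$

*The matrix $\Sigma_2$ is block diagonal. Its blocks are combinations, with bounded coefficients, of $\mathsf L_B$ and $\mathsf R_B$ with $B=\Phi_0(\tau)$ or $B=\Phi_0^\dagger(\tau)$.*

Lemmas 2.2 and 2.3 are proved in Appendix A.

Everything below also applies when $X$ is a real Ginibre matrix, of any size. In that case $Z$ is an independent copy of $X$, the terms with $\|\cdot\|_*$ and $\Sigma_2$ are absent, and one takes $\Gamma=1+N^{-1}\operatorname{Tr}|G|$. No partial traces are needed.

## 3. Local laws

Let $\omega>0$ be the unique solution of

$$\psi(\omega):=\frac\eta\omega+\frac r{\omega^2+|z|^2}=1 .$$

Put $\mu=\omega/(\omega^2+|z|^2)$ and $M(\omega)=-(\mathbf z+i\omega)^{-1}$. For fixed $\alpha,c\in(0,1/4)$, let $\mathbf D$ be the set of parameters with

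$$0\le s\le t,\quad0\le r\le1,\quad|z|\le1/c,\quad\eta\ge N^{-1+\alpha},\quad c\le\omega\le1/c .$$

On $\mathbf D$ the quantities $\mu$ and $r+\eta$ are bounded below, and $\omega$ has bounded derivatives. Increasing $\eta$ up to 2 does not leave $\mathbf D$. Since $\omega^2\ge r-|z|^2$, the points $z$ near $z_0$, with $r\ge1-t$ and $N^{-1+\alpha}\le\eta\le2$, are included for small $c$.

With $F=\begin{pmatrix}0&I\\0&0\end{pmatrix}$, define

$$W=N^{-1/2}|G|^{1/2}F|G|^{1/2},\qquad J_q(\eta_1,\eta_2)=N^{-q}\operatorname{Tr}\big(\eta_1P(\eta_1)\,\eta_2Q(\eta_2)\big)^q .$$

**Theorem 3.1.** *Uniformly on $\mathbf D$:*

*(a) $\Gamma\prec1$ and $[G]=M(\omega)+O_\prec(\Lambda)$.*

*(b) $\|W\|_2\prec1$ and $\|W\|_4\prec\Lambda^{1/8}$.*

*(c) If $r=1$, $|z|\le1-c$ and $\eta\le N^{-\gamma/10}$, then $J_1(\eta,\eta)=1+O_\prec(N^{-\gamma/10}+\sqrt\Lambda)$.*

### 3.1. Transport along characteristics

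A characteristic is obtained by fixing $s,z,\omega$ and putting $\eta_r=\omega-r\mu$. If it is followed from a point of $\mathbf D$ back to $r=0$, it stays in $\mathbf D$, the quantity $\Lambda$ decreases, and $\int dr/\eta_r\le C\log N$.

For a function $f_r(Y)$ define the drift

$$\mathcal Lf=\partial_rf+\tfrac12\mathbb E_Z\mathrm D^2f[Z_s,Z_s].$$

Along a characteristic,

$$\mathcal LG=G\Sigma G,\qquad\Sigma=\mathbb E_Z\mathbf Z_sG\mathbf Z_s-i\mu .$$

**Lemma 3.2.** *Let $p$ be even. Let $f_r$ take Hermitian matrix values and be polynomially bounded together with its first two derivatives. Suppose that on $[r_0,r_1]$*

$$\|f_{r_0}\|_p\prec a,\qquad\|\mathcal Lf_r\|_p\prec a_r,\qquad\|\mathbb E_Z(\mathrm Df_r[Z_s])^2\|_{p/2}\prec b_r ,$$

*with deterministic right-hand sides that are at least $N^{-C}$. Then $\|f_{r_1}\|_p\prec a+\int a_r\,dr+(\int b_r\,dr)^{1/2}$.*

*Proof.* Let $q$ be a multiple of $2p$ and put $y=\mathbb E\|f_r\|_p^q$. By (2.2), $\dot y=\mathbb E\,\mathcal L\|f\|_p^q$. The second derivative of $\|f\|_p^q$ in a Hermitian direction $\xi$ is at most $C\|f\|_p^{q-p}\operatorname{tr}f^{p-2}\xi^2$. Hölder's inequality gives $\dot y\le N^{o(1)}(a_ry^{1-1/q}+b_ry^{1-2/q})$. Integrate, and apply Markov's inequality with $q$ large. ∎

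### 3.2. Proof of Theorem 3.1(a)

Put $\hat\omega=\eta+r\varrho$. Assume that on $\mathbf D\cap\{\eta\ge\eta_0\}$, for a small $\kappa\ge0$,

$$\Gamma\prec N^\kappa,\qquad\hat\omega\ge\tfrac c2N^{-\kappa}\ \text{ w.o.p.}\tag{3.1}$$

We show that (3.1) then holds there with $\kappa=0$.

*The normalised trace.* Consider

$$\mathcal R=[(\sqrt r\,\mathbf X_s+ir\varrho)G]=I+(\mathbf z+i\hat\omega)[G].$$

In $\mathbb E|\mathcal R_{ij}|^{2q}$, apply (2.2) to the matrix $\mathbf X_s$ in one of the factors.

When the derivative falls on the adjacent $G$, it cancels $ir\varrho[G]$ up to an error $CN^{-1}\mathcal E(G,G)\le C\Lambda\Gamma^2$.

When it falls on another factor, use the second expression for $\mathcal R$. The derivative of $\mathcal R$ is at most $C\Gamma\|[G\mathbf Z_sG]\|$. By (2.4)–(2.6),

$$\mathbb E_Z\|[\mathbf Z_sG]\|^2\le\frac{C\Lambda\Gamma^2}N,\qquad\mathbb E_Z\|[G\mathbf Z_sG]\|^2\le\frac{C\Lambda\Gamma^2}{N\eta^2}.$$

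So these terms are at most $C\Lambda^2\Gamma^3|\mathcal R_{ij}|^{2q-2}$. Hence $\mathcal R\prec N^{C\kappa}\Lambda$.

Now $[G]=M(\hat\omega)(I-\mathcal R)$. Its $(1,1)$ entry gives $\psi(\hat\omega)=1+O(\|\mathcal R\|/\hat\omega^2)$. The function $\psi$ is decreasing, and $|\psi'|$ is bounded below near $\omega$. Therefore

$$|\hat\omega-\omega|+\|[G]-M(\omega)\|\prec N^{C\kappa}\Lambda .\tag{3.2}$$

*The partial traces.* Apply Lemma 3.2 to the four matrices $h=\tau-\mu\,\mathcal T(I)$, which vanish at $r=0$. Their drifts are $\mathcal T(-i(G\Sigma G)_{jj})$. For any $2N\times2N$ matrix $S$,

$$\|\mathcal T((GSG)_{jj})\|\le\|S\|\,\Gamma/\eta ,\tag{3.3}$$

because $GG^*=G^*G\le|G|/\eta$.

In $\Sigma_2$ substitute $\tau=h+\mu\mathcal T(I)$. By Lemmas 2.1 and 2.3 and by (3.2), $\Sigma$ is the sum of a matrix of norm $O_\prec(N^{C\kappa}\Lambda)$ and multiplication operators by $\Phi_0(h)$ and $\Phi_0^\dagger(h)$.

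Consider a map $B\mapsto\mathcal T(G_{ji}\mathsf L_BG_{ij})$, or its analogue with $\mathsf R_B$. By (3.3) its $\infty\to\infty$ norm is at most $\Gamma/\eta$. Its transpose is a map of the same kind. By duality and interpolation the same bound holds for every $p\to p$ norm. With (2.1) we get

$$\|\mathcal Lh\|_p\prec N^{C\kappa}\eta^{-1}\big(d^{1/p}\Lambda+\varepsilon^{2/p}\max\|h\|_p\big),$$

where the maximum is over the four matrices.

For the fluctuation, take $\mathcal T=\mathcal T_L$; the other case is symmetric. Let $v\in\mathbb C^d$ be a unit vector, and let $(a_l)$ be the columns of $|G|_{jj}^{1/2}$. The $i$th coordinate of $\mathrm Dh[Z_s]v$ has modulus $d^{-1}|\operatorname{Tr}\mathbf Z_sG\,\mathsf L_{ve_i^*}G|$, where $\mathsf L_{ve_i^*}$ is placed in the block $jj$. By (2.4) and (2.6),

$$\mathbb E_Z\|\mathrm Dh[Z_s]v\|^2\le\frac{C\Lambda\Gamma}{\eta d^2}\sum_{i,l,l'}|\operatorname{tr}a_l^*ve_i^*a_{l'}|^2=\frac{C\Lambda\Gamma}{\eta d^2}\sum_{l,l'}\|a_{l'}a_l^*v\|^2\le\frac{C\Lambda\Gamma^3}\eta .$$

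Thus a bound $\|h\|_p\prec\vartheta$ along a characteristic improves to

$$\|h\|_p\prec N^{C\kappa}\big(\varepsilon^{2/p}\vartheta+d^{1/p}\sqrt\Lambda\big),$$

with $\Lambda$ taken at the endpoint.

First fix $p$ so large that $d^{1/p}\le\Lambda^{-1/4}$ throughout $\mathbf D$. Then choose $\kappa$ small in terms of $p$, $\alpha$ and $\gamma$. Starting from $\vartheta=N^2$, finitely many iterations give

$$\|h\|\le\|h\|_p\prec N^{C\kappa}d^{1/p}\sqrt\Lambda .\tag{3.4}$$

In particular $\|\tau\|\le C$ w.o.p. We also have

$$|G|\le I+C\sum_{y=2^j\eta\le2}\operatorname{diag}\big(yP(y),yQ(y)\big),\qquad j\geq 0.\tag{3.5}$$

Hence $\Gamma\prec1$. Together with (3.2), this is (3.1) with $\kappa=0$.

For $\eta\ge1$, (3.1) is trivial. When $\eta$ is divided by $N^\kappa$, the matrix $|G|$ grows, and $\hat\omega$ decreases, by at most the factor $N^\kappa$. So finitely many steps cover $\mathbf D$.

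Finally, repeat the argument with $\kappa=0$ and arbitrary $p$. This proves (a). By (3.4) it also gives

$$\|\Sigma\|\prec\sqrt\Lambda .\tag{3.6}$$

### 3.3. Proof of Theorem 3.1(b) and (c)

Let $G_1,G_2$ be the resolvents at $\eta_1,\eta_2$, each following its own characteristic. Evaluate $G$, $W$ and $\Lambda$ at $\eta=\min(\eta_1,\eta_2)$. Then

$$J_q=(-N)^{-q}\operatorname{Tr}(G_1FG_2F^*)^q .$$

By (3.5), the bound $\|Y\|\prec1$ and the triangle inequality,

$$\|W\|_{2q}^{2q}\prec\max J_q(y,y'),\qquad q=1,2,\tag{3.7}$$

where $y,y'$ run over the dyadic multiples of $\eta$ in $[\eta,\max(\eta,2)]$.

Suppose that $\|W\|_2^2\prec w$ on $\mathbf D$, for a deterministic $w\ge1$. This is trivially true with $w=CN^2$.

Let $A_j$ denote any product of $j+1$ of our resolvents, separated by $j$ factors $F$ or $F^*$. Then $A_j=N^{j/2}|G|^{1/2}\tilde A_j|G|^{1/2}$, where $\tilde A_j$ is a product of contractions and of $j$ factors $W$ or $W^*$. Hölder's inequality and (2.5) give

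$$\|\tilde A_j\|_2\prec w^{j/2}\ \ (j\ge1),\qquad\|A_1\|_1\prec N\sqrt{w/\eta},\qquad\|A_j\|_1\prec(Nw)^{j/2}/\eta\ \ (j\ge2).\tag{3.8}$$

By (2.4) and (2.6), $\mathbb E_Z(\mathrm DJ_q[Z_s])^2\prec\Lambda w^{2q}/\eta$.

The drift of $J_q$ consists of two kinds of terms. Those of the form $N^{-q}\operatorname{Tr}\Sigma A_{2q}$ are $O_\prec(\sqrt\Lambda\,w^q/\eta)$, by (3.6). The others are

$$N^{-q}\,\mathbb E_Z\operatorname{Tr}A_j\mathbf Z_sA_{2q-j}\mathbf Z_s=N^{-q}\operatorname{Tr}A_j\mathcal S[A_{2q-j}]+O_\prec(\Lambda w^q/\eta),\qquad1\le j<2q.\tag{3.9}$$

For $q=2$, the main term of (3.9) is at most $CN^{-3}\|A_j\|_1\|A_{4-j}\|_1\prec\sqrt\Lambda\,w^2/\eta$.

For $q=1$, multiplying out the blocks shows that the main term has modulus at most

$$2\eta_1\eta_2\,\big|N^{-1}\operatorname{Tr}Y^*P(\eta_1)P(\eta_2)\big|^2 .$$

We have $\partial_z\varrho(y)=yN^{-1}\operatorname{Tr}Y^*P(y)^2$. By the resolvent identity, the normalised trace above is $2/(\eta_1+\eta_2)$ times the average of $\partial_z\varrho(y)$ over $y$ between $\eta_1$ and $\eta_2$.

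Second derivatives of $[G]$ in $z$ are of the form $[A_2]$, and so are $O_\prec(w/\eta)$. Compare a first derivative with a difference quotient of step $\sqrt{\Lambda\eta/w}$ and use part (a). This gives

$$\|\nabla_z([G]-M)\|\prec\sqrt{\Lambda w/\eta}\tag{3.10}$$

on the domain with a slightly larger $c$. The main term is therefore $O_\prec(1+\Lambda w/\eta)$.

At $r=0$ we have $J_1=O(1)$ and $J_2=O(1/N)$. Lemma 3.2 gives

$$J_1\prec1+\sqrt\Lambda\,w,\qquad J_2\prec\sqrt\Lambda\,w^2 .$$

Since $c$ is arbitrary, we may iterate finitely many times using (3.7). This gives $w=1$ and proves (b).

For (c), take $\eta_1=\eta_2$ and start at $r_0=1-N^{-\gamma/10}$. There $\eta_{r_0}\asymp N^{-\gamma/10}$ and $\Lambda\le2\varepsilon$. We have

$$J_1=-\partial_{\bar z}[G]_{21},\qquad M_{21}=-\bar z\,(1-\eta/\omega)/r .$$

So (3.10) gives $J_1=1+O_\prec(N^{-\gamma/10})$ at $r_0$. Apply Lemma 3.2 to $J_1-1$ on $[r_0,1]$, with the drift bound $1+\sqrt\Lambda/\eta$ just obtained. ∎

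Let $\sigma_1\le\sigma_2\le\dots$ be the singular values of $Y$. Since $\varrho\asymp1$, dyadic summation shows that w.o.p., for $z$ near $z_0$ and $r\ge1-t$,

$$\#\{j:\sigma_j\le y\}\asymp Ny,\qquad N^{-1+\alpha}\le y\le1 .\tag{3.11}$$

## 4. Operations with a small Gaussian component

**Proposition 4.1.** *The point processes $\{\sqrt N(\lambda_j(X_t)-z_0)\}$ are tight. Their laws are asymptotically the same whether $X$ comes from (1.1) or from the real Ginibre ensemble of even size $N$ or $N+1$.*

In this section $Y^0=\sqrt{1-t}\,X-z$ and $Y=Y^0+\sqrt t\,\Xi$. Theorem 3.1 applies to both matrices.

### 4.1. Small singular values

Let $y=tN^\alpha$. Let $\Pi$ be the projection onto the left singular vectors of $Y^0$ with singular value at most $y$. By (3.11) its rank is at most $CNy$. We claim that w.o.p.

$$\|x\|=1,\quad\|x^*Y\|\le y/4\quad\Longrightarrow\quad\|\Pi x\|\ge1/4 .\tag{4.1}$$

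Let $P^0,Q^0$ be the resolvents of $Y^0$ at $y$. Chevet's inequality and Gaussian concentration [23] give

$$\|(P^0)^{1/4}\sqrt t\,\Xi\,(Q^0)^{1/4}\|\prec\sqrt{t/y}.$$

Obtain $Y^\sharp$ from $Y^0$ by raising all singular values below $y$ to $y$. A Neumann series gives $\|(Y^\sharp+\sqrt t\,\Xi)^{-1}\|\le2/y$. Hence $\|x^*Y\|\ge y/2-y\|\Pi x\|$, which proves (4.1).

For a real unit vector $e$, the number $1/\|Y^{-1}e\|$ is the distance from the row $e^TY$ to the span of the rows in the orthogonal directions. As in [24], it is below $u\sqrt{t/N}$ with probability at most $Cu$. In particular $\mathbb P(\sigma_1(Y)\le u)\le N^Cu$.

Now take $N^\alpha=T$. Apply the same bound to an orthonormal basis of a real subspace, of dimension at most $CT^2$, whose complexification contains the range of $\Pi$. With (4.1) this yields

$$\mathbb P(\sigma_1(Y)\le u/N)\le CT^3u,\qquad N^{-1}\le u\le1,\tag{4.2}$$

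uniformly for $z$ near $z_0$.

### 4.2. Deleting rows

From now on in this section, $z=z_0$, $m=\lfloor T^{1/10}\rfloor$ and $\eta=m/N$. Let $u_j\in\mathbb F^N$ be the left singular vectors of $Y^0$. We restrict to the event, depending only on $X$, on which (3.11) holds for $Y^0$.

Replace the $m^3$ smallest singular values of $Y^0$ by zero. This shifts the Gaussian matrix $Y$ by a matrix of squared Hilbert–Schmidt norm $O(m^9/N^2)$. The likelihood ratio has second moment at most $\exp(Cm^9/T)=1+o(1)$. The law of $(X,Y)$ therefore changes by $o(1)$ in total variation, and events of overwhelming probability keep that property.

We work with the modified matrix. Given $X$, its rows $u_j^*Y$ with $j\le m^3$ are centred Gaussian and independent of all other rows.

Split these indices into $m^2$ blocks of size $m$. Let $U$ have as columns the vectors $u_j$ of one block, and let $U_\perp$ have all the other $u_j$ as columns. Write

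$$U^*Y=\sqrt{t/N}\,g,\qquad Y_1=U_\perp^*Y .$$

Then $g$ is a standard Gaussian $m\times N$ matrix over $\mathbb F$, independent of $(X,Y_1)$. Define $P_1,Q_1$ from $Y_1$ as before, and put $W_1=N^{-1/2}P_1^{1/4}U_\perp^*Q_1^{1/4}$. The pseudo-inverse of $Y_1$ is denoted by $Y_1^+$.

**Lemma 4.2.** *We have*

$$\|Y_1^+\|\prec1/\eta,\qquad\|W_1\|_2\prec1,\qquad\|W_1\|_4\prec m^{-1/8}.$$

*The block can be chosen so that $\mathbb E\operatorname{Tr}U^*Q_1^{1/2}U\le N^{o(1)}T/m^2$.*

*Proof. The pseudo-inverse.* Split the rows of $Y_1$ that lie in the range of $\Pi$ into at most $CNy/m$ groups, each of size $p\le m/4$.

The diagonal block of $(Y_1Y_1^*)^{-1}$ belonging to a group is $(\mathcal Y\mathcal Y^*)^{-1}$. Here $\mathcal Y$ is the $p\times(m+p)$ restriction of these rows to the kernel of the other rows of $Y_1$. Given the other rows, $\mathcal Y$ is Gaussian with a mean of rank at most $p$. After a rotation, $m$ of its columns are centred. So $\mathcal Y\mathcal Y^*\ge cmt/N$ with probability at least $1-e^{-cm}$ [23].

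The norm of a positive matrix is at most the sum of the norms of its diagonal blocks. Hence the compression of $(Y_1Y_1^*)^{-1}$ to the range of $\Pi$ has norm at most $CN^\alpha/\eta^2$. Apply (4.1) to the lowest left singular vector of $Y_1$. Since $\alpha$ is arbitrary, the first bound follows.

*The matrix $W_1$.* The Schur complement formula gives $U_\perp P_1U_\perp^*\le P$. We claim that w.o.p.

$$Q_1(y)\le C\,\mathbb E_gQ(y)\quad\text{for all }y\ge\eta .\tag{4.3}$$

Work in an eigenbasis of $Q_1(y)$, with eigenvalues $q_l$. Let $g_l$ be the columns of $U^*Y$ in this basis. By sign symmetry $\mathbb E_gQ$ is diagonal, and

$$1/Q_{jj}=q_j^{-1}+g_j^*\Big(I+\sum_{l\ne j}q_lg_lg_l^*\Big)^{-1}g_j .$$

By (3.11) and $Y_1^*Y_1\le Y^*Y$, at least $3m$ of the $q_l$ exceed $c/y^2$. The formula for the mean of an inverse Wishart matrix then bounds the expectation of the last term by $Cy^2\le Cq_j^{-1}$. Jensen's inequality gives (4.3).

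Since $Q(\eta)^{1/2}=\frac2\pi\int_0^\infty Q(\sqrt{\eta^2+y^2})\,dy$, we obtain

$$Q_1^{1/2}\le C\,\mathbb E_gQ^{1/2},\qquad U_\perp P_1^{1/2}U_\perp^*\le P^{1/2}.$$

Therefore $\|W_1\|_{2q}^2\le C\,\mathbb E_g\|W\|_{2q}^2$ for $q=1,2$. Theorem 3.1(b) applies, with $\Lambda\le2/m$.

*The choice of the block.* Changing the signs of the rows $u_j^*Y$ with $j\le m^3$ preserves both the law of $Y$ and the matrix $Q$. Averaging over these signs gives

$$N\,\mathbb E\|W\|_2^2=\mathbb E\operatorname{Tr}P^{1/2}Q^{1/2}\ge\sum_{j\le m^3}\mathbb E\,(u_j^*P^{1/2}u_j)(u_j^*Q^{1/2}u_j).$$

Let $Q'$ be the resolvent at $t$ with the row $v=u_j^*Y$ deleted. Then $u_j^*P(t)u_j=t^{-2}(1+vQ'v^*)^{-1}$, and $vQ'v^*\prec(t/N)\operatorname{Tr}Q'\prec1$. Also $P(\eta)^{1/2}\ge tP(t)$. So $1/(u_j^*P^{1/2}u_j)\prec t$, and

$$\sum_{j\le m^3}\mathbb E\,u_j^*Q^{1/2}u_j\le N^{o(1)}T .$$

Choose the block with the smallest contribution, and use $Q_1^{1/2}\le C\,\mathbb E_gQ^{1/2}$. ∎

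### 4.3. Reduction to a small determinant

Put $Y(\zeta)=Y-\zeta/\sqrt N$ and $H=N^{-1/2}Y_1^+U_\perp^*$. Then $U_\perp^*Y(\zeta)=Y_1(I-\zeta H)$. Let $\mathcal N_0$ be an isometry from $\mathbb F^m$ onto $\ker Y_1$, and define

$$\mathcal N(\zeta)=(I-\zeta H)^{-1}\mathcal N_0,\qquad\mathcal N_1=H\mathcal N_0,\qquad\mathcal M(\zeta)=-\zeta t^{-1/2}U^*\mathcal N(\zeta).$$

The matrix $Y(\zeta)(I-\zeta H)^{-1}$ is block triangular, with rows split by $U,U_\perp$ and columns split by $\ker Y_1$ and its complement. Hence

$$\det Y(\zeta)=\text{const}\cdot\det(I-\zeta H)\,\mathcal F(\zeta),\qquad\mathcal F(\zeta)=\det\big(g\,\mathcal N(\zeta)+\mathcal M(\zeta)\big).\tag{4.4}$$

By Lemma 4.2, $Y_1^+=Q_1^{1/4}SP_1^{1/4}$ with $\|S\|\prec1$. So $H=Q_1^{1/4}(SW_1)Q_1^{-1/4}$, and

$$\mathcal N(\zeta)=\sqrt\eta\,Q_1^{1/4}(I-\zeta SW_1)^{-1}\mathcal N_0,\qquad\sqrt\eta\,\|Q_1^{1/4}\|\le1 .$$

Let $R=m^{1/100}$. We expand the inverse and use Lemma 4.2. There is an event of probability $1-o(1)$, depending only on $(X,Y_1)$, on which the following holds for all $|\zeta|\le R$. The factor $\det(I-\zeta H)$ does not vanish, and

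$$\|\mathcal N_1\|_2\le R,\qquad\|\mathcal N_1\|_4\le m^{-1/9},\qquad\|\mathcal N(\zeta)-\mathcal N_0-\zeta\mathcal N_1\|_2\le m^{-1/5},\qquad\|\mathcal M(\zeta)\|_2\le1 .\tag{4.5}$$

The last bound follows from $\|\mathcal M\|_2^2\le4|\zeta|^2(m/T)\operatorname{Tr}U^*Q_1^{1/2}U$ and Markov's inequality. We work on this event. Note that the columns of $\mathcal N(\zeta)-\mathcal N_0$ are orthogonal to those of $\mathcal N_0$.

**Lemma 4.3.** *The quantity $\theta=\|\mathcal N_1\|_2^2$ tends to 1 in probability.*

*Proof.* Define

$$L_y(\zeta)=\log\det\big(Y(\zeta)Y(\zeta)^*+y^2\big),\qquad\text{so that}\qquad\partial_\zeta\partial_{\bar\zeta}L_y=J_1(y,y).\tag{4.6}$$

Let $\mathcal I(f)$ be the mean of $f$ over the circle $|\zeta|=R$, minus $f(0)$. We compute $\mathcal I(L_0)$ in two ways.

Take $y=R/N$. Theorem 3.1(c) gives $\mathcal I(L_y)=R^2(1+o(1))$ in probability. Splitting the singular values at $y$ gives

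$$0\le L_y-L_0\le2Ny\,\varrho(y)\big(1+\log(1+\sigma_1^{-2})\big).\tag{4.7}$$

By Section 4.1, the right-hand side has expectation at most $RN^{o(1)}$. So $\mathcal I(L_0)=R^2(1+o(1))$ in probability.

On the other hand, (4.4) gives $\mathcal I(L_0)=\mathcal I(\log|\mathcal F|^2)$. By orthogonality and (4.5),

$$\log\det\mathcal N^*\mathcal N=|\zeta|^2\theta+o(1).$$

Lemma C.1 then shows that $\mathcal I(L_0)-R^2\theta$ has conditional $L^1$ norm $O(\log m)$. ∎

### 4.4. Proof of Proposition 4.1

Given $(X,Y_1)$, the matrix $A=g\mathcal N_0$ is a standard $m\times m$ Gaussian matrix. It is independent of

$$B(\zeta)=\sqrt m\,\big(g(\mathcal N(\zeta)-\mathcal N_0)+\mathcal M(\zeta)\big).$$

Write $A^{-1}=\sqrt m\,O_1\Delta O_2$. Here $\Delta$ is diagonal with decreasing positive entries $\Delta_l$, and $O_1,O_2$ are independent Haar orthogonal or unitary matrices. Then

$$\mathcal F(\zeta)/\mathcal F(0)=\det\big(I+\Delta O_2B(\zeta)O_1\big).$$

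The norm $\|\Delta\|_{3/2}$ is tight. Indeed, $\Delta_1$ is tight [25]. Deleting $i\ge2$ rows of $A$, interlacing and the inverse Wishart mean give $\mathbb E\sum_{l>i}\Delta_l^2\le1/(i-1)$. Hölder's inequality on dyadic blocks then bounds $\mathbb E\sum_{l>2}\Delta_l^{3/2}$.

By (4.5) and Lemma 4.3, locally uniformly in $\zeta$ and in probability,

$$\|B(\zeta)\|_2=O(m),\qquad\|B(\zeta)-\zeta\sqrt m\,g\mathcal N_1\|_2=o(m).$$

Let $\Delta^{(n)}$ retain the first $n$ entries of $\Delta$. Then $\|\Delta-\Delta^{(n)}\|_2\le n^{-1/6}\|\Delta\|_{3/2}$.

Apply Lemma C.2, and use Cauchy's formula to make the estimates locally uniform. It follows that $\mathcal F/\mathcal F(0)$ is tight as an analytic function. Moreover, as $N\to\infty$ and then $n\to\infty$, it is approximated in probability by

$$\det\big(I_n+\zeta\,\Delta^{(n)}\mathcal G\big),\tag{4.8}$$

where $\mathcal G$ is the upper left $n\times n$ corner of $\sqrt m\,O_2\,g\,\mathcal N_1O_1$.

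Given $O_1$ and $O_2$, the rows of $\mathcal G$ are independent centred Gaussian vectors. Their covariance is the corner of $m\,O_1^*\mathcal N_1^*\mathcal N_1O_1$. This corner has mean $\theta I_n$, and its entries have variance $O(\|\mathcal N_1\|_4^4)=o(1)$. So $\mathcal G$ converges in law to a standard Gaussian matrix over $\mathbb F$, independent of $\Delta$.

The asymptotic law of (4.8) thus depends only on $n$, $m$ and $\mathbb F$. We may use the same $T$ and $m$ for the Ginibre matrix of size $N$ or $N+1$. Hence the two families $\mathcal F/\mathcal F(0)$ have the same subsequential limits. These limits equal 1 at the origin, so Hurwitz's theorem gives the same conclusion for the zeros. ∎

## 5. Removing the Gaussian component

For non-real $z_0$ we have added complex noise to a real matrix. The next lemma shows that this is harmless. It is proved in Appendix B.

**Lemma 5.1.** *Let $z_0\notin\mathbb R$, $r=1$, $n=N^{\gamma/2}$ and $\eta=n/N$. If $z,z'$ lie within $CN^{-1/2}$ of $z_0$, then*

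$$\eta^4\,\mathbb E\operatorname{Tr}P(z)\overline{P(z')}\le N^{o(1)}n^{-1/3},$$

*and the same holds for $Q$.*

Put $\beta=\gamma/100$, and define $L_y(\zeta)$ by (4.6) with $Y=X_s-z_0$. We compare logarithms of determinants, as in [9].

**Lemma 5.2.** *Let $\ell_s=\int L_y(\zeta)\,\nu(d\zeta,dy)$. Here $\nu$ is a signed measure of bounded total variation, supported in $|\zeta|\le C$ and $N^{-1-\beta}\le y\le N^{-1}$. If $\phi$ is smooth and bounded with bounded derivatives, then*

$$|\mathbb E\phi(\ell_0)-\mathbb E\phi(\ell_t)|\le N^{-\gamma/10}.$$

*Proof.* Let $f=\phi(\ell_s)$, regarded as a function of $X_s$. By (2.2) and Gaussian integration by parts,

$$\frac d{ds}\mathbb Ef=\frac12\,\mathbb E\big(\mathrm D^2f[\Xi',\Xi']-\mathrm D^2f[Z,Z]\big).$$

The form $\mathrm D^2f[Z,Z]$ is an integral, with bounded coefficients, of terms $\operatorname{Tr}(G\mathbf Z)\operatorname{Tr}(G'\mathbf Z)$ and $\operatorname{Tr}G\mathbf ZG\mathbf Z$. For these resolvents $\Gamma\prec N^\beta$, by Theorem 3.1(a) and monotonicity in $y$. By Lemma 2.2 and (2.5), replacing $Z$ by a real Ginibre matrix costs $O_\prec(\varepsilon N^{1+2\beta})$. For $\mathbb F=\mathbb R$ it remains only to integrate over $s\le t$.

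For $\mathbb F=\mathbb C$, the real and complex Ginibre averages differ by terms $N^{-1}\operatorname{Tr}G_{21}(G'_{21})^T$ and their conjugates. Split both resolvents at the singular value $n/N$. By (3.11) the upper parts have Hilbert–Schmidt norm $O(N/\sqrt n)$, while $\|G\|_2\prec N^{1+\beta}$.

Let $\mathcal U,\mathcal V$ and $\mathcal U',\mathcal V'$ contain the lower left and right singular vectors of the two matrices. The two lower parts contribute at most

$$N^{1+2\beta}\,\|\mathcal U^*\overline{\mathcal U'}\|_2\,\|\mathcal V^*\overline{\mathcal V'}\|_2 .$$

At $\eta=n/N$ we have $\mathcal U\mathcal U^*\le2\eta^2P$ and $\mathcal V\mathcal V^*\le2\eta^2Q$. By Lemma 5.1, the whole term therefore has expected modulus at most $N^{1+2\beta+o(1)}n^{-1/3}$. Integration over $s\le t$ gives the bound $TN^{2\beta-\gamma/6+o(1)}$. ∎

**Proof of Theorem 1.1.** We first transfer (4.2) to $X$. Fix $\zeta$ in a bounded set, and take $y=N^{-1-\beta/2}$ and $\ell=L_{2y}(\zeta)-L_y(\zeta)$.

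If $\sigma_1\le y$, then $\ell\ge\log(5/2)$. By (3.11),

$$\sum_j\sigma_j^{-2}\prec\sigma_1^{-2}+N^2 .$$

So $\ell\prec N^{-\beta/2}$ on the event $\sigma_1\ge N^{-1-\beta/4}$. Apply Lemma 5.2 to a smooth step function and use (4.2). For both $s=0$ and $s=t$ we obtain

$$\mathbb P\big(\sigma_1(Y(\zeta))\le N^{-1-\beta/2}\big)\le2N^{-\beta/5}.$$

Now let $y=N^{-1-\beta}$. Since $L_y-L_0\le y^2\sum\sigma_j^{-2}$, for each such $\zeta$ we have

$$\mathbb P\big(L_y(\zeta)-L_0(\zeta)>N^{-\beta/2}\big)\le3N^{-\beta/5}.\tag{5.1}$$

To control the exceptional $\zeta$, fix a disc $\mathcal B$ centred at 0. Put $\alpha=\beta/100$ and $y_1=N^{-1+\alpha}$. By Theorem 3.1(c) and a net argument, w.o.p. $0\le\partial\bar\partial L_{y_1}\le2$ on $4\mathcal B$. So there is a harmonic function $\mathfrak h$ on $4\mathcal B$ with $\mathfrak h-C\le L_{y_1}\le\mathfrak h$.

The function $u=L_0-\mathfrak h$ is subharmonic and non-positive. By (4.7) and the bound on $\sigma_1$, we have $u(0)\ge-N^{2\alpha}$ with probability $1-o(1)$. The Riesz representation and Harnack's inequality then give $\|u\|_{L^2(\mathcal B)}\le CN^{2\alpha}$.

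Since $0\le L_y-L_0\le-u$, the Cauchy–Schwarz inequality and (5.1) show that

$$\int_{\mathcal B}(L_y-L_0)\,d^2\zeta\longrightarrow0\quad\text{in probability.}\tag{5.2}$$

For real $f\in C_c^\infty(\mathbb C)$, Girko's formula reads

$$\sum_jf\big(\sqrt N(\lambda_j(X_s)-z_0)\big)=\frac1{4\pi}\int\nabla^2f\;L_0\,d^2\zeta .$$

By (5.2) we may replace $L_0$ by $L_y$. Lemma 5.2 then shows that these statistics have asymptotically the same law for $X$ and $X_t$.

The same conclusion holds when $X$ is a real Ginibre matrix. Proposition 4.1 connects the two models at time $t$, and the Ginibre limit is the one recalled in Section 1. The laws of these linear statistics determine the law of a point process, which completes the proof. ∎

## 6. Concluding remarks

We have proved that the local bulk spectrum of a random quantum operation is that of the real Ginibre ensemble. This holds for the flat measure, and it continues to hold when the environment is an arbitrarily small power of the system. The convergence obtained is that of point processes in distribution. We have not proved convergence of the correlation functions, which would require uniform integrability of the local counts.

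The assumption $k\ge d^\delta$ is used in Section 3.2, where the contraction factor $\varepsilon^{2/p}$ must be small for an exponent $p$ with $d^{1/p}\sqrt\Lambda\ll1$. Environments of bounded size are outside the reach of this argument. So are the quadratised rectangular maps of [5], since quadratisation is nonlinear and does not preserve (2.2).

## Appendix A. Proofs of Lemmas 2.1, 2.2 and 2.3

*Proof of Lemma 2.1.* We can write $K_i=\mathsf G_iS^{-1/2}$, where $S=\sum\mathsf G_i^*\mathsf G_i$ and the $\mathsf G_i$ are independent complex Gaussian matrices with entries of variance $1/(kd)$.

The variables $k\|\mathsf G_i\|^2$ have uniformly exponential tails. By the subexponential matrix Bernstein inequality [26], the three sums

$$S,\qquad\textstyle\sum\mathsf G_i\mathsf G_i^*,\qquad\sum\mathsf G_i\otimes\overline{\mathsf G}_i$$

lie within $O_\prec(k^{-1/2})$ of their means in operator norm. The means are $I$, $I$ and the map $b\mapsto\operatorname{tr}(b)I/d$. Both claims follow. ∎

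*Proof of Lemma 2.2.* Expand into blocks and factorise a block of $A$ and a block of $B$. Each expression becomes a sum of covariances (2.3) over two indices $l,j$. Two of the four arguments are the $l$th columns of the factors for $A$, or their adjoints. The other two are the $j$th columns of the factors for $B$, or their adjoints.

In each factorisation one factor is estimated in $\|\cdot\|_2$ and the other in $\|\cdot\|_\flat$. By the definition of $\|\cdot\|_*$, we may choose which is which separately for each term of (2.3). We use the inequalities

$$\sum_{l,j}\|x_ly_j\|_2^2\le d\,\|\mathcal X\|_2^2\|\mathcal Y\|_\flat^2,\qquad\Big\|\sum_lx_ly_l\Big\|_2\le\sqrt d\,\|\mathcal X\|_2\|\mathcal Y\|_\flat ,\tag{A.1}$$

which also hold with the products reversed.

Consider a term containing $\Phi_0$. If $a,a'$ carry the same index, sum over both indices first and use the second inequality twice. Otherwise, choose the factorisations so that each of $aa'$ and $bb'$ contains one factor of each type. Then use the Cauchy–Schwarz inequality and the first inequality. In both cases $\|\Phi_0\|_{2\to2}\le\varepsilon$ supplies the factor $\varepsilon$.

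A term containing $\Phi^\dagger$ is the trace of a product of four matrices. By cyclicity, it splits into two adjacent pairs, each carrying one $l$ and one $j$. Choose $a$ to be of Hilbert–Schmidt type and the other member of its pair to be of type $\flat$. The second pair then also contains one factor of each type.

We have $\|\Phi^\dagger(a)\|_2\le\varepsilon\|a\|_2$ for traceless $a$. By the Kadison–Schwarz inequality, the unital completely positive map $\Phi^\dagger$ does not increase $\|\cdot\|_\flat$. So (A.1) applies again.

Every term is thus at most $C(d^2/N)\,\varepsilon\|A\|_*\|B\|_*$. ∎

*Proof of Lemma 2.3.* Test $\mathbb E_Z\mathbf Z_sG\mathbf Z_s$ between two unit vectors. Factorise each block of $G$ into two factors, each equal to a block of $|G|^{1/2}$ times a contraction. Both factors have $\flat$-norm at most $\sqrt\Gamma$.

The Ginibre terms give $i\varrho$ in the diagonal blocks. In the off-diagonal blocks they give transposed terms of norm at most $1/(N\eta)$. In the off-diagonal blocks, each of the pairs $(a,a')$ and $(b,b')$ contains one test vector. The argument above, with the test vectors of Hilbert–Schmidt type, bounds all remaining terms there by $C\varepsilon\Gamma$.

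In the diagonal blocks, the terms of (2.3) containing $\Phi_0$ form $\Sigma_2$. In the block $11$ the map $\Phi^\dagger$ acts on the test vectors, so its terms are $O(\varepsilon^2\Gamma)$. In the block $22$ they are at most $C\|\Phi^\dagger P^{1/4}\|_\flat^2$. It remains to prove that

$$\|\Phi^\dagger P^{1/4}\|_\flat^2\prec\varepsilon^2\Gamma .$$

For $a\in\mathcal H$, the matrix $\Phi^\dagger(a)$ is $\sqrt N(d\sqrt k)^{-1}X^*a$ plus a multiple of $I$. The multiples of $I$ form a family with squared $\flat$-norm at most $d^{-2}\varepsilon^2\operatorname{Tr}P^{1/2}\le C\varepsilon^2\Gamma$. So it suffices to show that $\|X^*P^{1/4}\|_\flat^2\prec\Gamma$.

If $\eta\ge c/2$, this follows from $\|X\|\prec1$. Otherwise $r\ge c/2$, and we write

$$\sqrt{r(1-s)}\,X^*=Y^*+\bar z-\sqrt{rs}\,\Xi^* .$$

For the first term use $Y^*P^{1/2}Y\le\|Y\|^2Q^{1/2}$. The second is immediate. For the third,

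$$s\,\|\Xi^*P^{1/4}\|_\flat^2\le(s/d)\,\|\Xi\|^2\operatorname{Tr}P^{1/2}\prec sd\,\Gamma\le\Gamma .$$

∎

## Appendix B. Proof of Lemma 5.1

Let $G'$ be the Hermitised resolvent of $\overline{X_s-z'}$ at $\eta$. Let $E_j$ be the projection onto the $j$th block, where $j=1$ for $P$ and $j=2$ for $Q$. Put $A=GE_jG'$ and $\mathcal K=[A]$. If $\chi$ denotes the quantity to be bounded, then

$$|\mathbb E\mathcal K_{jj}|=\frac\chi{n\eta},\qquad\mathbb E\|A\|_2^2=\frac\chi{\eta^4}.$$

As in Section 2.3, $\|G\|_2,\|G'\|_2\prec\sqrt n/\eta$, and $\|G\|_*,\|G'\|_*\prec\sqrt N$, and $\|A\|_*\prec\sqrt N/\eta$.

Take block traces and expectations in the identity $(\mathbf X_s-\mathbf z-i\eta)A=E_jG'$, and apply (2.2). The derivative of $G$ gives $-i\varrho\mathcal K$. The derivative of $G'$ gives $-(1-s)\mathcal S[A][G']$. By Lemma 2.2, the errors are at most $CN^{-1}(\mathcal E(A,G)+\mathcal E(A,G'))$.

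Let $M$ and $M'$ be the values of $M(\omega)$ at $z_0$ and $\bar z_0$. Since $s+N^{-1/2}\le\Lambda\le2/n$, Theorem 3.1(a) gives

$$\big\|\mathbb E\mathcal K-M\,\mathcal S[\mathbb EA]\,M'\big\|\le N^{o(1)}\Big(1+\frac{\mathbb E\|\mathcal K\|}n+\frac{\sqrt\chi}{n^{3/2}\eta}+\frac\varepsilon\eta\Big).\tag{B.1}$$

The diagonal entries on the left form a closed linear system for $(\mathbb E\mathcal K_{11},\mathbb E\mathcal K_{22})$. As $\eta\to0$, its matrix tends to

$$\begin{pmatrix}1-z_0^2&1-|z_0|^2\\1-|z_0|^2&1-\bar z_0^2\end{pmatrix}.$$

The determinant is $4(\operatorname{Im}z_0)^2>0$. So the right-hand side of (B.1) also bounds $\chi/(n\eta)$.

To estimate $\mathcal K$, split $G$ at the singular value $n^{2/3}\eta$. By (3.11), the lower part has rank $O(n^{5/3})$, and the upper part has Hilbert–Schmidt norm $O(n^{1/6}/\eta)$. Hence

$$\mathbb E\|\mathcal K\|\le CN^{-1}\mathbb E\|A\|_1\le N^{o(1)}\eta^{-1}\big(n^{-1/6}\sqrt\chi+n^{-1/3}\big).$$

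Multiply (B.1) by $n\eta$, and use $n\varepsilon=1/n$ and $n\eta\le1/n$. This gives $\chi\le N^{o(1)}(n^{-1/6}\sqrt\chi+n^{-1/3})$, which proves the lemma. ∎

## Appendix C. Two estimates for random determinants

**Lemma C.1.** *Let $g$ be a standard real or complex Gaussian $m\times N$ matrix, with $m\ge2$. Let $\mathcal N$ and $\mathcal M$ be complex matrices of sizes $N\times m$ and $m\times m$, with $\mathcal N^*\mathcal N\ge I$ and $\|\mathcal M\|_2\le1$. Then*

$$\mathbb E\,\big|\log|\det(g\mathcal N+\mathcal M)|^2-\log\det\mathcal N^*\mathcal N-\log m!\big|\le C\log m .$$

*Proof.* Multiplying on the right by $(\mathcal N^*\mathcal N)^{-1/2}$, we may assume that $\mathcal N$ is an isometry. Write the squared modulus of the determinant as $\xi_m\cdots\xi_1$. Here $\xi_l$ is the squared distance of row $m-l+1$ from the span of the preceding rows.

Given those rows, $\xi_l$ is the squared norm of a Gaussian vector in $\mathbb R^{2l}$. Its mean has norm at most 1, and its covariance is at most $I$ and has trace $l$. So $\xi_l/l$ has mean $1+O(1/l)$ and variance $O(1/l)$.

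At least $2l/3$ eigenvalues of the covariance are at least $1/4$, so $\mathbb P(\xi_l\le ul)\le(Cu)^{l/3}$ for small $u$. Expanding the logarithm, the conditional mean and second moment of $\log(\xi_l/l)$ are both $O(1/l)$. Sum the means, and bound the remaining martingale in $L^2$. ∎

The next lemma averages exterior powers over the group. A related average appears in Section 4.2 of [5].

**Lemma C.2.** *Let $O_1,O_2$ be independent Haar matrices in $O(m)$ or $U(m)$. On the set $\|\Delta\|_{3/2}\le S$, $\|B\|_2\le Sm$, the map*

$$(\Delta,B)\mapsto\det(I+\Delta O_2BO_1)\in L^2$$

*is bounded, and it is uniformly continuous for the distance $\|\Delta-\Delta'\|_2+\|B-B'\|_2/m$. Both properties hold uniformly in $m$.*

*Proof.* Expand the determinant as $\sum_j\operatorname{Tr}\wedge^j(\Delta O_2BO_1)$. The representation $\wedge^j\mathbb C^m$ is irreducible for both groups. Schur orthogonality, applied twice, gives

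$$\big\|\operatorname{Tr}\mathcal A\,(\wedge^jO_2)\,\mathcal B\,(\wedge^jO_1)\big\|_{L^2}=\|\mathcal A\|_2\|\mathcal B\|_2\Big/\binom mj .\tag{C.1}$$

Moreover,

$$\|\wedge^j\Delta\|_2\le\|\wedge^j\Delta\|_{3/2}\le\frac{S^j}{j!^{2/3}},\qquad\|\wedge^jB\|_2\le\frac{(Sm)^j}{j!^{1/2}},\qquad\binom mj\ge\frac{m^j}{e^jj!}.$$

The $j$th term therefore has $L^2$ norm at most $(eS^2)^j/j!^{1/6}$, which is summable. For fixed $j$, (C.1) and telescoping of tensor powers show that the term is Lipschitz, uniformly in $m$. ∎

## References

[1] J. Ginibre. Statistical ensembles of complex, quaternion, and real matrices. *J. Math. Phys.* 6:440–449, 1965.

[2] R. Grobe, F. Haake and H.-J. Sommers. Quantum distinction of regular and chaotic dissipative motion. *Phys. Rev. Lett.* 61:1899, 1988.

[3] L. Sá, P. Ribeiro and T. Prosen. Complex spacing ratios: a signature of dissipative quantum chaos. *Phys. Rev. X* 10:021019, 2020.

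[4] W. Bruzda, V. Cappellini, H.-J. Sommers and K. Życzkowski. Random quantum operations. *Phys. Lett. A* 373:320–324, 2009.

[5] J. Fischmann, W. Bruzda, B. A. Khoruzhenko, H.-J. Sommers and K. Życzkowski. Induced Ginibre ensemble of random matrices and quantum operations. *J. Phys. A* 45:075203, 2012.

[6] M. B. Hastings. Random unitaries give quantum expanders. *Phys. Rev. A* 76:032315, 2007.

[7] C. E. González-Guillén, M. Junge and I. Nechita. On the spectral gap of random quantum channels. arXiv:1811.08847.

[8] C. Lancien, P. Oliveira Santos and P. Youssef. Limiting spectral distribution of random self-adjoint quantum channels. arXiv:2311.12368.

[9] T. Tao and V. Vu. Random matrices: universality of local spectral statistics of non-Hermitian matrices. *Ann. Probab.* 43:782–874, 2015.

[10] A. Maltsev and M. Osman. Bulk universality for complex non-Hermitian matrices with independent and identically distributed entries. arXiv:2310.11429.

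[11] S. Dubova and K. Yang. Bulk universality for complex eigenvalues of real non-symmetric random matrices with i.i.d. entries. arXiv:2402.10197.

[12] M. Osman. Bulk universality for real matrices with independent and identically distributed entries. arXiv:2402.04071.

[13] M. Osman. Bulk universality for sparse complex non-Hermitian random matrices. arXiv:2508.03631.

[14] P. J. Forrester and T. Nagao. Eigenvalue statistics of the real Ginibre ensemble. *Phys. Rev. Lett.* 99:050603, 2007.

[15] A. Borodin and C. D. Sinclair. The Ginibre ensemble of real random matrices and its scaling limits. *Commun. Math. Phys.* 291:177–224, 2009.

[16] L. Erdős and H.-T. Yau. *A Dynamical Approach to Random Matrix Theory.* American Mathematical Society, 2017.

[17] E. Meckes. On the approximate normality of eigenfunctions of the Laplacian. *Trans. Amer. Math. Soc.* 361:5377–5399, 2009.

[18] M. Ledoux, I. Nourdin and G. Peccati. Stein's method, logarithmic Sobolev and transport inequalities. *Geom. Funct. Anal.* 25:256–306, 2015.

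[19] P. von Soosten and S. Warzel. Random characteristics for Wigner matrices. *Electron. Commun. Probab.* 24, 2019.

[20] G. Cipolloni, L. Erdős and D. Schröder. Mesoscopic central limit theorem for non-Hermitian random matrices. *Probab. Theory Relat. Fields* 188:1131–1182, 2024.

[21] T. Tao and V. Vu. Random matrices: the distribution of the smallest singular values. *Geom. Funct. Anal.* 20:260–297, 2010.

[22] M. Krishnapur. From random matrices to random analytic functions. *Ann. Probab.* 37:314–346, 2009.

[23] R. Vershynin. *High-Dimensional Probability.* Cambridge University Press, 2018.

[24] A. Sankar, D. A. Spielman and S.-H. Teng. Smoothed analysis of the condition numbers and growth factors of matrices. *SIAM J. Matrix Anal. Appl.* 28:446–476, 2006.

[25] A. Edelman. Eigenvalues and condition numbers of random matrices. *SIAM J. Matrix Anal. Appl.* 9:543–560, 1988.

[26] J. A. Tropp. User-friendly tail bounds for sums of random matrices. *Found. Comput. Math.* 12:389–434, 2012.
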